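\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\IH}{{\mathbb H}}
\newcommand{\aA}{{\cal A}}
\newcommand{\BB}{{\cal B}}
\newcommand{\EE}{{\cal E}}
\newcommand{\FF}{{\cal F}}
\newcommand{\KK}{{\cal K}}
\newcommand{\MM}{{\cal M}}
\newcommand{\NN}{{\cal N}}
\newcommand{\TT}{{\cal T}}
\newcommand{\WW}{{\cal W}}
\newcommand{\XX}{{\cal X}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fg}{{\mathfrak g}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
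\numberwithin{equation}{section}

\begin{document}
\title{A phase transition for the randomly forced Navier--Stokes system on the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the 2D Navier--Stokes system with linear friction on the whole plane, without decay at infinity. It is driven by a deterministic force and by a Gaussian noise that is white in time and homogeneous in space. In finite volume, a non-degenerate noise leads to a unique stationary measure. We prove that this fails in infinite volume. For any viscosity and friction, there is a smooth time-periodic force, with range in a fixed space of trigonometric polynomials of dimension~$4$, such that the system has at least two stationary measures for every sufficiently weak noise. The proof rests on a controllability theorem: four Fourier modes suffice to make the flow perform a step of any cellular automaton, uniformly on the plane and simultaneously for all initial states in a ball of~$L^\infty$.
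\end{abstract}

\section{Introduction}
\label{s1}
We consider the Navier--Stokes system with linear friction on the plane:
\begin{equation} \label{1.1}
\p_tu-\nu\Delta u+\alpha u+(u\cdot\nabla)u+\nabla p=f(t,x),\quad \diver u=0,\quad x\in\R^2.
\end{equation}
Here $u$ and~$p$ are the velocity and the pressure, $\nu>0$ is the viscosity, and $\alpha>0$ is the friction coefficient (without friction, the mean velocity would be conserved). The initial state
\begin{equation} \label{1.2}
u(0,x)=u_0(x)
\end{equation}
is not required to decay at infinity. The force has the form
\begin{equation} \label{1.3}
f=h+\p_t\nabla^\bot\Psi,\qquad \Psi(t)=\e\,g*W(t),
\end{equation}
where $h$ is deterministic and $T$-periodic in time, $g$ is a real Schwartz function, and $W(t)$, $t\in\R$, is a cylindrical Wiener process in~$L^2(\R^2)$. The noise is thus white in time, smooth and homogeneous in space, and its correlations decay rapidly. If~$\hat g$ has no zeros, then it acts on every non-zero frequency.

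The values~$u(kT)$ form a Markov chain, and the basic question of its ergodic theory is whether the stationary measure is unique. We show that, in general, it is not. Let~$E$ be the four-dimensional space spanned by $k^\bot\cos(k\cdot x)$ and $k^\bot\sin(k\cdot x)$ with $k=(1,0)$ and $k=(1,1)$.

\medskip
\noindent
{\bf Main Theorem.}
{\it For any $\nu,\alpha>0$, there is a smooth time-periodic function $h:\R\to E$ such that, for any Schwartz function~$g$ and any sufficiently small $\e>0$, problem~\eqref{1.1}, \eqref{1.3} has at least two stationary measures. Both are invariant under the translations by~$2\pi\Z^2$.}

\medskip
A precise statement is given in Section~\ref{s2}. The force~$h$ and its period depend on~$\nu$ and~$\alpha$, but not on the noise. Our method needs a time-dependent~$h$, and it does not decide what happens when~$h$ is constant in time or zero.

In finite volume the answer is the opposite one. If the noise acts on sufficiently many modes, then the stationary measure is unique, however weak the noise and however large the deterministic force; see~\cite{KS}, and~\cite{DD} for time-periodic forces. On the torus, a few noisy modes are enough~\cite{HM,KNS}. Uniqueness has been extended to finite-energy solutions of~\eqref{1.1} by Nersesyan and Zhao~\cite{NZ}; see also~\cite{Zh} for flows in a pipe. For homogeneous noise, the best understood model is the Burgers equation on the line, whose ergodic stationary states are determined by the mean velocity~\cite{BCK,BL,DGR}. Coexistence of phases is classical for gradient systems such as the $\phi^4_2$ model~\cite{GJS}. Out of equilibrium, it was proved by Toom~\cite{To} for noisy cellular automata and transferred to coupled map lattices by Gielis and MacKay~\cite{GM}. We know of no earlier example for the Navier--Stokes system.

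The force~$h$ is constructed by control theory. Agrachev and Sarychev~\cite{AS} proved that a few Fourier modes make the Navier--Stokes system on the torus approximately controllable. Shirikyan~\cite{Sh} carried their approach over to non-decaying solutions of the Burgers equation on the line; there the control depends on the initial state, and the approximation is local in space. In finite volume, controllability is a tool for proving uniqueness of a stationary measure~\cite{KNS}. Here we use it to disprove uniqueness. We show that one $E$-valued control, the same for all initial states in a ball, makes the flow apply a prescribed local rule in all cells of the plane at once (Theorem~\ref{t2.3}). We then take for this rule Toom's majority vote. The noise is unbounded on the plane and takes the solution out of every ball, and the pressure is non-local. These two difficulties are overcome with a weighted a priori estimate and a force that alternates between two levels of strength.

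Several ideas are borrowed. The small-time form of saturation follows Glatt-Holtz, Herzog, and Mattingly~\cite{GHM}. Diagonal commutators of linearised Euler operators were used for Galerkin truncations by Bedrossian and Punshon-Smith~\cite{BP}, and polynomial approximation with respect to a parameter is a device of ensemble control~\cite{LK}. Zelik~\cite{Ze} combined local energy estimates with the maximum principle for the vorticity to study bounded solutions of~\eqref{1.1}; see also~\cite{CK} for growing solutions of the Euler equations. Our last step joins Toom's contours, in the form given by G\'acs~\cite{Ga}, with a counting argument for lattice animals~\cite{CGGK}.

\smallskip
Section~\ref{s2} states the results and describes the steps of the proof. Section~\ref{s3} is devoted to the Cauchy problem for bounded and slowly growing solutions. The steps are carried out in Section~\ref{s4}.

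\subsection*{Notation}
We write $\langle y\rangle=(1+|y|^2)^{1/2}$, $x^\bot=(-x_2,x_1)$, and $\omega=\curl u=\p_1u_2-\p_2u_1$. All velocity fields are divergence-free. The open disc of radius~$R$ centred at~$x$ is~$B_R(x)$, and $B_R=B_R(0)$. We fix a radial function $\chi\in C_0^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on~$B_1$, and set $\chi_R=\chi(\cdot/R)$.

\smallskip
\noindent
$\|\cdot\|_\infty$ is the norm of~$L^\infty(\R^2)$, and $\|\cdot\|_s$ is the H\"older norm of order $s=\frac32,\frac52,\dots$

\smallskip
\noindent
$X$ is the space of real divergence-free fields that are bounded with all their derivatives. A subset of~$X$ is bounded if it is bounded in every norm~$\|\cdot\|_s$. A {\it plane wave\/} is a real field $k^\bot(a\cos(k\cdot x)+b\sin(k\cdot x))$ with $k\in\Z^2\setminus\{0\}$.

\smallskip
\noindent
$m(D)$ is the Fourier multiplier with symbol~$m$, and~$\FF L^1$ is the algebra of Fourier transforms of integrable functions. Recall that $H^2(\R^2)\subset\FF L^1$. The spectrum of a function is the support of its Fourier transform.

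\smallskip
\noindent
$\Pi$ is the Leray projection, $\BB(u,v)=\Pi\diver(u\otimes v)$ is the projection of $(u\cdot\nabla)v$, $\BB(u)=\BB(u,u)$, and $L_Uv=\BB(U,v)+\BB(v,U)$.

\smallskip
\noindent
The letters~$C$ and~$c$ stand for positive constants that may change from line to line.

\section{Main results and scheme of their proof}
\label{s2}
For $K\ge1$, let~$\XX_K$ be the set of continuous divergence-free fields such that
\begin{equation} \label{2.1}
|u(x)|+|\omega(x)|\le K\log^K(e+|x|)\ \mbox{ a.e.},\qquad
\int_{\R^2}\langle x\rangle^{-4}\exp\bigl(\langle\omega\rangle^{3/2}\bigr)\,dx\le K.
\end{equation}
These sets are compact for locally uniform convergence. Their union~$\XX$ is our phase space. By Theorem~\ref{t3.5} below, problem~\eqref{1.1}--\eqref{1.3} is well posed in~$\XX$.

\begin{definition}
A Borel probability measure~$\mu$ on~$\XX$ is {\it stationary\/} if~$u(T)$ has law~$\mu$ whenever~$u_0$ has law~$\mu$ and is independent of~$W$.
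\end{definition}

We attach one coordinate to each cell of the lattice~$2\pi\Z^2$. Take a real radial function $b\in C_0^\infty(\{|\xi|>\frac12\})$ that is positive for $1\le|\xi|\le3$, and set
$$
\hat\phi(\xi)=2\pi i\,\xi^\bot b(\xi)\Bigl(\sum_{k\in\Z^2}|\xi+k|^2b(\xi+k)^2\Bigr)^{-1/2}.
$$
Then~$\phi$ is a real divergence-free Schwartz field, and its translates $\phi_n=\phi(\cdot-2\pi n)$, $n\in\Z^2$, are orthonormal in~$L^2$. We put
$$
\ell_n(u)=\int_{\R^2}u\cdot\phi_n\,dx,\qquad u^\pm=\pm\sum_n\phi_n,\qquad c_\phi=\sup_x\sum_n|\phi_n(x)|.
$$

\begin{theorem} \label{t2.2}
For any $\nu,\alpha>0$, there are $T>0$ and a $T$-periodic function $h\in C^\infty(\R,E)$ with the following property. For any Schwartz function~$g$, there are $\e_0,c>0$ such that, for $0<\e\le\e_0$, the solution of~\eqref{1.1}--\eqref{1.3} with $u_0=u^\pm$ satisfies
\begin{equation} \label{2.2}
\IP\bigl\{\pm\ell_n(u(kT))\ge\tfrac12\bigr\}\ge1-e^{-c/\e^2}\quad\mbox{for all integers $k\ge0$ and all $n\in\Z^2$}.
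\end{equation}
Moreover, there are two distinct stationary measures~$\mu^\pm$, invariant under the translations by~$2\pi\Z^2$, such that $\mu^\pm\{\pm\ell_0\ge\frac12\}\ge1-e^{-c/\e^2}$.
\end{theorem}

The main ingredient is a deterministic controllability theorem. Let $S_\tau^\eta u_0$ be the value at time~$\tau$ of the solution of~\eqref{1.1}, \eqref{1.2} with $f=\eta$, and let $S_\tau=S_\tau^0$. A {\it filter\/} is a radial function $\theta\in C_0^\infty(B_{1/4})$ such that $\theta\ge0$ and $\theta(0)=1$.

\begin{theorem} \label{t2.3}
Let $\NN\subset\Z^2$ be finite, let $G:\R^\NN\to\R$ be continuous, and let~$\theta$ be a filter. For any $R,\delta>0$, there are $\tau\in(0,\delta)$ and $\eta\in C_0^\infty((0,\tau),E)$ such that
$$
\Bigl\|S_\tau^\eta u_0-\theta(D)u_0-\sum_{n\in\Z^2}G\bigl(\ell_{n+m}(u_0),\,m\in\NN\bigr)\phi_n\Bigr\|_\infty<\delta
\quad\mbox{whenever $\|u_0\|_\infty\le R$}.
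$$
\end{theorem}

The term~$\theta(D)u_0$ is present because the control cannot change the mean velocity. Theorem~\ref{t2.3} is proved in Steps~1--3 below, and Theorem~\ref{t2.2} in Steps~4 and~5.

\medskip
\underline{\sl Step~1: Saturation}.
We control maps, rather than individual states.

\begin{definition}
A map $\Phi:X\to X$ that takes bounded sets to bounded sets is {\it attainable\/} if, for any bounded $\MM\subset X$ and any $\delta>0$, there are $\tau\in(0,\delta)$ and $\eta\in C_0^\infty((0,\tau),E)$ such that $\|S_\tau^\eta u-\Phi(u)\|_\infty<\delta$ for all $u\in\MM$.
\end{definition}

\begin{proposition} \label{p2.5}
For any plane wave~$U$, the maps $u\mapsto u+U$ and~$e^{-L_U}$ are attainable.
\end{proposition}

\underline{\sl Step~2: Linear operations}.
For $k\in\Z^2$ and $m\in C_0^\infty(\R^2\setminus\{0,-k\})$, we set
$$
\Op_k(m)u=\nabla^\bot\Delta^{-1}\bigl(e^{ik\cdot x}m(D)\curl u\bigr).
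$$
Let~$\KK$ be the class of real operators that are finite sums of operators~$\Op_k(m)$ with~$m$ supported in $\{|\xi|>\frac12,\ |\xi+k|>\frac12\}$. A study of the Lie algebra generated by the operators~$L_U$ gives the following result.

\begin{proposition} \label{p2.6}
For any filter~$\theta$ and any $A\in\KK$, the map $\theta(D)+A$ is attainable.
\end{proposition}

\underline{\sl Step~3: Multiplication}.
Operators of class~$\KK$ allow us to store several scalar functions in disjoint frequency bands and to combine them linearly. The Reynolds stress of a rapidly oscillating wave produces the square of a stored function. We thus obtain all polynomial rules, and Theorem~\ref{t2.3} follows.

\medskip
\underline{\sl Step~4: Construction of the force}.
We measure the local size of the noise by
$$
[\Psi](t,x)=\max_{|j|\le4}\ \sup_{0<|s-t|\le1}|s-t|^{-1/3}\bigl|\p_x^j\Psi(t,x)-\p_x^j\Psi(s,x)\bigr|.
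$$
A deterministic path~$\Psi$ is called {\it regular\/} if it is locally $\frac13$-H\"older in time with values in each of the spaces~$C_b^j(\R^2)$. The next proposition says that a cell follows the majority rule when the noise is small near it, even if it is large far away or long ago.

\begin{proposition} \label{p2.7}
There are $T,\delta>0$ and a $T$-periodic function $h\in C^\infty(\R,E)$ with the following property. Let~$u$ be the solution with $u_0=u^\pm$ and a regular path~$\Psi$. Let $k\ge0$ be an integer and let $n\in\Z^2$ be such that
\begin{equation} \label{2.3}
[\Psi](t,x)\le\delta\bigl(1+|t-kT|+|x-2\pi n|\bigr)^{1/1000}\quad\mbox{for all $(t,x)$}.
\end{equation}
If $\pm\ell_{n+m}(u(kT))\ge\frac12$ for at least two vectors $m\in\{0,e_1,e_2\}$, then we have $\pm\ell_n(u(kT+T))\ge\frac12$.
\end{proposition}

\underline{\sl Step~5: Peierls argument}.
By Toom's lemma, a cell with a wrong value belongs to a connected space-time set in which the rule is violated at a quarter of the sites or more. We show that the existence of such a set is unlikely. This gives~\eqref{2.2}, and the measures~$\mu^\pm$ are obtained by averaging in time.

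\section{Cauchy problem}
\label{s3}
In this section, $h$ is a bounded continuous function of time with range in~$E$.

\subsection{Bounded solutions and a weighted estimate}
\label{s3.1}
A {\it solution\/} on~$[0,t_1]$ is a function such that $|u|\le C\langle x\rangle^{1/10}$ and
\begin{equation} \label{3.1}
u(t)=e^{t(\nu\Delta-\alpha)}u_0+\int_0^te^{(t-s)(\nu\Delta-\alpha)}\bigl((h-\BB(u))\,ds+d\nabla^\bot\Psi(s)\bigr).
\end{equation}
The integral with respect to~$\Psi$ is defined pathwise, by integration by parts. The kernel of $e^{t\nu\Delta}\Pi\diver$ is bounded by $C(\sqrt t+|x|)^{-3}$, so the nonlinear term is well defined. Formula~\eqref{3.1} fixes the pressure gradient. If $\Pi\diver F=\diver F+\nabla p$ and $0\le q\le1.95$, then
\begin{equation} \label{3.2}
\inf_{c\in\R}\|p-c\|_{L^2(B_{2R})}\le CR^q\sup_{R'\ge R}(R')^{-q}\|F\|_{L^2(B_{R'})}.
\end{equation}
Indeed, the part of~$F$ in~$B_{4R}$ is treated by the $L^2$ bound for Riesz transforms. The remaining part gives a pressure whose gradient on~$B_{2R}$ is at most $C\int_{|y|>4R}|F|\,|y|^{-3}dy$, and we sum over dyadic annuli.

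Let $u_0\in X$ and let~$\Psi$ be regular. The contraction principle gives a unique bounded local solution. It is continuous in time with range in~$X$ and can be continued as long as it stays bounded. The following estimate shows, in particular, that it is global.

\begin{proposition} \label{p3.1}
There is $\Lambda_0=\Lambda_0(\nu,\alpha)\ge2$ with the following property. Let~$u$ be a bounded solution on~$[0,t_1]$ with $u_0\in X$ and a regular path~$\Psi$. Given $(t_0,x_0)\in\R\times\R^2$ and $\Lambda\ge\Lambda_0$, set
$$
r(t,x)=\bigl(\Lambda^2+|t-t_0|^2+|x-x_0|^2\bigr)^{1/2}.
$$
Suppose that $|u_0|+|\curl u_0|\le r(0,\cdot)^{0.01}$ and that $|h|+|\curl h|$ and~$[\Psi]$ do not exceed~$r^{0.01}$ on $[0,t_1]\times\R^2$. Then $|u|+|\omega|\le r^{0.9}$ on $[0,t_1]\times\R^2$.
\end{proposition}

\begin{proof}
We take $x_0=0$. The constants below depend only on~$\nu$ and~$\alpha$. The function $t\mapsto\sup_xr^{-0.9}|u|$ is continuous and is less than~$1$ at $t=0$. It therefore suffices to show that, for large~$\Lambda$, the inequality $|u|\le r^{0.9}$ on~$[0,t_2]$ implies that $|u|+|\omega|\le Cr^{0.83}$ on the same interval.

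\smallskip
{\sl Step~1: Smoothing the noise}. Take $\varphi\in C_0^\infty(-1,1)$ with unit integral and a number $m\in(0,1)$. Set
$$
\zeta(t,x)=\int\bigl(\Psi(t,x)-\Psi(s,x)\bigr)\kappa(t,s,x)\,ds,\qquad \kappa=r^m\varphi\bigl(r^m(t-s)\bigr),\quad r=r(t,x).
$$
The kernel is supported in $|t-s|\le r^{-m}$, and we have $\int|\p_x^j\kappa|\,ds\le C$, $\int|\p_t\p_x^j\kappa|\,ds\le Cr^m$, and $\int\p_t\kappa\,ds=0$. Hence, for $|j|\le4$,
$$
|\p_x^j\zeta|\le Cr^{0.01-m/3},\qquad|\p_x^j\p_t(\Psi-\zeta)|\le Cr^{0.01+2m/3}.
$$
Put $z=\nabla^\bot\zeta$ and $v=u-z$. Then
\begin{equation} \label{3.3}
\p_tv-\nu\Delta v+\alpha v+(u\cdot\nabla)(v+z)+\nabla p=f_1,\qquad|f_1|+|\curl f_1|\le Cr^{0.01+2m/3}.
\end{equation}

{\sl Step~2: Vorticity}. Take $m=0.9$ and let $\mathcal L=\p_t+u\cdot\nabla-\nu\Delta$. By~\eqref{3.3},
$$
|(\mathcal L+\alpha)\curl v|=|\curl f_1-u\cdot\nabla\Delta\zeta|\le Cr^{0.61},\qquad|\mathcal L\,r^{0.61}|\le C\Lambda^{-0.1}r^{0.61}.
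$$
For large~$\Lambda$, a multiple of~$r^{0.61}$ is thus a barrier for the bounded functions~$\pm\curl v$. The maximum principle gives $|\omega|\le Cr^{0.61}$.

\smallskip
{\sl Step~3: Energy}. Now take $m=0.06$, so that $|z|+|\nabla z|\le C\Lambda^{-0.01}$ and $|f_1|\le Cr^{0.05}$. For $\lambda\ge1$, set
$$
R=\lambda\,r(t,0),\qquad y_\lambda(t)=R^{-2.1}\int\chi_R|v|^2dx,\qquad Y=\sup_{\lambda\ge1,\ t\le t_2}y_\lambda(t)<\infty.
$$
We have $|\dot R|\le R/\Lambda$, and $r\le3R$ on~$B_{2R}$. For $R'\ge R$, it follows that
$$
\|u\|_{L^2(B_{R'})}\le C(1+\sqrt Y)(R')^{1.05},\qquad\|u\otimes u\|_{L^2(B_{R'})}\le C(1+\sqrt Y)(R')^{1.95}.
$$
Multiply~\eqref{3.3} by~$\chi_Rv$ and integrate. By~\eqref{3.2}, the terms containing $(p-c)\,v\cdot\nabla\chi_R$, $|v|^2u\cdot\nabla\chi_R$, and $|v|^2\Delta\chi_R$ are at most $C(1+Y)R^2$. Those containing~$\nabla z$ or~$\dot R$ are at most $C\Lambda^{-0.01}(1+Y)R^{2.1}$, and the one containing~$f_1$ is at most $C\sqrt Y R^{2.1}$. Therefore,
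$$
\dot y_\lambda+2\alpha y_\lambda\le C\Lambda^{-0.01}(1+Y)+C\sqrt Y,\qquad y_\lambda(0)\le C.
$$
For large~$\Lambda$, this gives $Y\le C$.

\smallskip
{\sl Step~4: Interpolation}. On a disc~$B_l(x)$, the field~$u$ is the sum of a harmonic function and the Biot--Savart field of the restriction of~$\omega$ to that disc. Hence
$$
|u(x)|\le Cl^{-1}\|u\|_{L^2(B_l(x))}+Cl\,\|\omega\|_{L^\infty(B_l(x))}.
$$
With $l=r^{0.22}$, both terms are at most~$Cr^{0.83}$.
\end{proof}

We shall use two standard facts about the case $\Psi=0$. First, by parabolic smoothing and the above bound, the solution is global for every $u_0\in L^\infty$ (cf.~\cite{GMS}). For $\tau>0$, the map~$S_\tau^\eta$ is Lipschitz continuous on balls of~$L^\infty$ and takes them to bounded subsets of~$X$. Second, let~$V$, $V'$, $f$ be $X$-valued and let $\nu',\alpha'\ge0$. Then solutions of
$$
\p_tw-\nu'\Delta w+\alpha'w+\BB(V,w)+\BB(w,V')=f
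$$
satisfy, with~$C_s$ independent of~$\nu'$ and~$\alpha'$,
\begin{equation} \label{3.4}
\|w(t)\|_s\le C_s\|w(0)\|_s+C_s\int_0^t\bigl((\|V\|_s+\|V'\|_{s+1})\|w\|_s+\|f\|_s\bigr)\,dt'.
\end{equation}
This follows from the H\"older estimate for transport--diffusion equations and the pressure estimate $\|\BB(V,w)-(V\cdot\nabla)w\|_s\le C\|V\|_s\|w\|_s$; see~\cite[Chapter~3 and Section~7.1]{BCD}. Letting $\nu'\to0$, we see that~$L_U$ generates a group on~$X$ for every $U\in X$. This group is bounded in each norm~$\|\cdot\|_s$, locally uniformly in time.

\subsection{Compactness and uniqueness for growing solutions}
\label{s3.2}

\begin{lemma} \label{l3.2}
Let~$u_i$ be solutions on~$[0,t_1]$ corresponding to the same~$h$ and to paths~$\Psi_i$. Suppose that $|u_i|+|\curl u_i|+[\Psi_i]\le C\langle x\rangle^{1/10}$ and that $[\Psi_i-\Psi]\to0$ locally uniformly. Then a subsequence converges locally uniformly to a solution corresponding to~$\Psi$.
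\end{lemma}

\begin{proof}
The bound for the vorticity gives local equicontinuity in~$x$. By the equation and~\eqref{3.2}, the functions $\p_t(u_i-\nabla^\bot\Psi_i)$ are bounded in~$H^{-2}_{\rm loc}$, so the sequence is also locally equicontinuous in~$t$. We apply the Arzel\`a--Ascoli theorem and pass to the limit in~\eqref{3.1} by dominated convergence.
\end{proof}

\begin{lemma} \label{l3.3}
Let~$u$ and~$u'$ be solutions on~$[0,t_1]$ with the same data. If there is~$K$ such that $u(t)\in\XX_K$ for all~$t$, then $u=u'$.
\end{lemma}

\begin{proof}
The second inequality in~\eqref{2.1} gives $\|\omega\|_{L^4(B_1(x))}\le C\log^{2/3}(e+|x|)$. The decomposition used in Step~4 above and the Calder\'on--Zygmund inequality show that, for $l\ge4$,
$$
\|\nabla u\|_{L^4(B_1(x))}\le C\log l\sup_{y\in B_l(x)}\|\omega\|_{L^4(B_1(y))}+Cl^{-1}\|u\|_{L^\infty(B_l(x))}.
$$
Taking $l=4\log^K(e+|x|)$, we obtain $\|\nabla u\|_{L^4(B_1(x))}\le C\log^{3/4}(e+|x|)$.

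The difference $w=u-u'$ vanishes at $t=0$ and satisfies
$$
\p_tw-\nu\Delta w+\alpha w=-\diver F-\nabla p,\qquad F=u'\otimes w+w\otimes u.
$$
Since $F,p\in L^\infty_tL^2_{\rm loc}$, we have $w\in L^2_tH^1_{\rm loc}$, and we may multiply the equation by~$\chi_R^2w$. Let $y_R=\|\chi_Rw\|_{L^2}^2$ with $R\ge2$. The inequality $\|f\|_{L^{8/3}}^2\le C\|f\|_{L^2}^{3/2}\|f\|_{H^1}^{1/2}$ on unit squares and Young's inequality give
$$
\int\chi_R^2|\nabla u|\,|w|^2dx\le\nu\|\nabla(\chi_Rw)\|_{L^2}^2+\tfrac12A\,y_R\log R,
$$
with~$A$ independent of~$R$ and~$t$. Put $q(t)=\frac54+\frac12At$ and $Y(t)=\sup_{R\ge2}R^{-2q}y_R$. The growth condition on solutions implies that~$Y$ is bounded. For $t\le1/(2A)$, we have $q\le\frac32$ and $\|F\|_{L^2(B_R)}\le CR^{q+0.1}\sqrt Y$. By~\eqref{3.2}, all the terms containing derivatives of~$\chi_R$ are then at most~$CR^{2q}Y$. Thus $\frac{d}{dt}(R^{-2q}y_R)\le CY$, and Gronwall's inequality gives $Y=0$ for $t\le1/(2A)$. We repeat the argument until we reach~$t_1$.
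\end{proof}

\subsection{The Markov chain}
\label{s3.3}
Fix $T>0$. For $q=(k,n)\in\Z\times\Z^2$, let~$\Theta_q$ be the supremum of~$[g*W]$ over the cell $[kT,kT+T]\times(2\pi n+[0,2\pi]^2)$.

\begin{lemma} \label{l3.4}
There are $c,\lambda_0>0$ such that, for any finite $I\subset\Z^3$ and any $\lambda\ge\lambda_0$,
$$
\IP\{\Theta_q>\lambda\mbox{ for all }q\in I\}\le\exp(-c\lambda^2|I|).
$$
\end{lemma}

\begin{proof}
The sum $\sum_{q\in I}\Theta_q$ is a seminorm of a Gaussian field. By the theorems of Kolmogorov and Fernique, its mean is at most~$C|I|$. For a Cameron--Martin path $W=\int_0^tf\,ds$, the Sobolev embedding gives $\sum_q\Theta_q^2\le C\|g*f\|_{L^2(\R,H^6)}^2\le C\|f\|_{L^2}^2$. The seminorm is therefore Lipschitz along the Cameron--Martin space, with constant~$C|I|^{1/2}$. By the Gaussian concentration inequality, it exceeds~$\lambda|I|$ with probability at most $\exp(-c\lambda^2|I|)$ when~$\lambda$ is large.
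\end{proof}

\begin{theorem} \label{t3.5}
For any $u_0\in\XX$, problem~\eqref{1.1}--\eqref{1.3} almost surely has a unique solution on~$\R_+$. It is adapted, takes values in~$\XX$, and has the following properties.
\begin{itemize}
\item[\rm(a)] For any $\delta>0$, there is~$K$ such that $\IP\{u(t)\in\XX_K\}\ge1-\delta$ for all $t\ge0$.
\item[\rm(b)] If $u_0^i\to u_0$ in one of the sets~$\XX_K$, then the corresponding solutions almost surely converge locally uniformly.
\item[\rm(c)] If $u_0\in X$, then~$u$ is almost surely the locally uniform limit of the bounded solutions~$u^N$ corresponding to~$u_0$ and~$\chi_N\Psi$, and these satisfy~\eqref{3.5} below.
\end{itemize}
\end{theorem}

\begin{proof}
Let $Q(y)=\exp(\langle y\rangle^{3/2})$; this is a convex function. If $u_0\in X$, we set $u_0^N=u_0$. Otherwise, we write $u_0=\nabla^\bot\psi_0$ with $\psi_0(0)=0$ and let~$u_0^N$ be the mollification of $\nabla^\bot(\chi_N\psi_0)$ at scale~$1/N$. Since $\Delta(\chi_N\psi_0)-\chi_N\curl u_0=O(N^{-1/2})$, all the fields~$u_0^N$ lie in one set~$\XX_K$. Let~$u^N$ be the bounded solution with data~$u_0^N$ and~$\chi_N\Psi$.

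Fix $t_0\ge0$ and put $d(t,x)=\log(e+|t-t_0|+|x|)$. By Lemma~\ref{l3.4} and the Borel--Cantelli lemma, the random variable $M=\sup([\Psi]/d)$ is finite. Its law does not depend on~$t_0$. We apply Proposition~\ref{p3.1} with an arbitrary centre~$(t,x)$ and with $\Lambda=C(M)\,d(t,x)^{100K}$, where~$C(M)$ is independent of~$N$ and~$t_0$. At the centre, this gives
\begin{equation} \label{3.5}
|u^N(t,x)|+|\omega^N(t,x)|\le C(M)\,d(t,x)^{100K}\quad\mbox{for $t\ge0$, $x\in\R^2$}.
\end{equation}

Next, let $\rho=(1+|t-t_0|^2+|x|^2)^{-2}$ and $Z^N(t)=\int\rho\,Q(\omega^N)\,dx$. Let~$\tau$ be the first time at which $\sup_x\rho^{1/4}|u^N|\ge A$. By~\eqref{3.5}, $\IP\{\tau<\infty\}\to0$ as $A\to\infty$, uniformly in~$N$ and~$t_0$. Before time~$\tau$, we have $|(\p_t+u^N\cdot\nabla+\nu\Delta)\rho|\le C_A\rho$. The function
$$
C_AQ(y)-\alpha yQ'(y)+C|Q'(y)|+CQ''(y)
$$
is bounded above, because $yQ'/Q$ grows like~$|y|^{3/2}$ while $Q''/Q\le C\langle y\rangle$. It\^o's formula for the vorticity equation now gives, up to time~$\tau$,
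$$
dZ^N\le C_A'\Bigl(\int\rho\,dx\Bigr)dt+d(\mbox{local martingale}).
$$
Since $Z^N(0)\le K$ and~$\rho$ is integrable over~$\R^3$, the maximal inequality for non-negative supermartingales shows that $\sup_{t\ge0}Z^N(t)$ is bounded in probability, uniformly in~$N$ and~$t_0$.

Take $t_0=0$. By~\eqref{3.5} and Lemma~\ref{l3.2}, the sequence~$\{u^N\}$ is almost surely relatively compact, and its limit points are solutions. By Fatou's lemma, we have $\liminf_N\sup_tZ^N<\infty$ almost surely. Since~$Q$ is convex, some limit point stays in one of the sets~$\XX_{K'}$ on every bounded time interval. By Lemma~\ref{l3.3}, it is the only solution, so the whole sequence converges. This proves existence, uniqueness, adaptedness, and~(c). The two estimates above, taken at $t=t_0$, prove~(a). Finally, \eqref{3.5} passes to the limit and is uniform when~$u_0$ varies in one of the sets~\eqref{2.1}. Hence~(b) follows from Lemmas~\ref{l3.2} and~\ref{l3.3}.
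\end{proof}

The construction is measurable in~$(u_0,W)$. If~$h$ is $T$-periodic, uniqueness and the independence of the increments of~$W$ show that~$u(kT)$ is a Markov chain in~$\XX$.

\section{Proof of Theorems~\ref{t2.2} and~\ref{t2.3}}
\label{s4}

\subsection{Saturation: proof of Proposition~\ref{p2.5}}
\label{s4.1}
Convergence of maps is understood in the norm~$\|\cdot\|_\infty$, uniformly on bounded subsets of~$X$. All the maps considered take bounded sets to bounded sets.

A limit of attainable maps is attainable, and so is a composition~$\Phi'\circ\Phi$. To see the latter, we first choose a control for~$\Phi'$ on the bounded set~$\Phi(\MM)$. Its resolving operator is Lipschitz on balls of~$L^\infty$, so it remains to approximate~$\Phi$ on~$\MM$ accurately enough. The same argument shows that if~$\Phi_\tau$ and~$\Phi'_\tau$ are attainable, then so is any limit of $\Phi_\tau'\circ S_\tau\circ\Phi_\tau$ as $\tau\to0$.

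Suppose that~$V(t)$, $0\le t\le\tau$, satisfies $\|V\|_{5/2}=O(\tau^{-1})$ and solves the equation with an error whose norm~$\|\cdot\|_{3/2}$ is~$O(\tau^{-1/2})$. Let~$u$ be the solution issued from~$V(0)$. Applying~\eqref{3.4} and Gronwall's inequality to $u-V$, we get $\|u(\tau)-V(\tau)\|_{3/2}=O(\tau^{1/2})$. We use this observation three times.

First, let $U\in E$, and let~$\varphi$ be a smooth function equal to~$0$ near~$0$ and to~$1$ near~$1$. The choice $V=v+\varphi(t/\tau)U$, $\eta=\p_tV$ shows that the translation by~$U$ is attainable.

Second, the choice $V=v+\tau^{-1/2}U-(t/\tau)\BB(U)$, $\eta=0$ shows that
\begin{equation} \label{4.1}
S_\tau(v+\tau^{-1/2}U)-\tau^{-1/2}U\to v-\BB(U)\quad\mbox{as $\tau\to0$},
\end{equation}
uniformly for~$v$ and~$U$ in bounded subsets of~$X$.

Let~$H$ be the vector space of those $U\in X$ for which the translations by all real multiples of~$U$ are attainable. By~\eqref{4.1}, the translation by~$-\BB(U)$ is attainable for $U\in H$. If $U,U'\in H$ are plane waves, then $\BB(U+cU')=cL_UU'$ for all $c\in\R$, so that $L_UU'\in H$. Let~$L_k$ be the operator~$L_U$ with $U=\nabla^\bot e^{ik\cdot x}$, and let $w_\xi=\nabla^\bot\Delta^{-1}e^{i\xi\cdot x}$. The vorticity equation gives
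\begin{equation} \label{4.2}
L_kw_\xi=\lambda_k(\xi)\,w_{\xi+k},\qquad\lambda_k(\xi)=(\xi^\bot\cdot k)\bigl(1-|k|^2/|\xi|^2\bigr).
\end{equation}
Thus, if~$H$ contains the plane waves with two non-parallel frequencies~$k$ and~$l$ of different lengths, then it contains those with frequencies $k\pm l$. From $(1,0)$ and~$(1,1)$, we obtain in turn $(0,1)$, $(2,1)$, $(2,0)$, $(2,-1)$, and~$(1,-1)$. From any frequency that is not on an axis, we can move to its four neighbours. Hence~$H$ contains all plane waves.

Third, let~$U$ be a plane wave with frequency~$k$, and let $c=\nu|k|^2+\alpha$. The choice $V=\tau^{-1}e^{-ct}U+e^{-(t/\tau)L_U}v$, $\eta=0$ gives
$$
S_\tau(v+\tau^{-1}U)-\tau^{-1}e^{-c\tau}U\to e^{-L_U}v.
$$
This completes the proof of Proposition~\ref{p2.5}.

\subsection{Linear operations: proof of Proposition~\ref{p2.6}}
\label{s4.2}

{\sl Step~1: A Lie algebra}.
Let~$\aA$ be the algebra of linear operators on the complexification of~$X$ that are bounded in every norm~$\|\cdot\|_s$. We give it the topology of the corresponding operator norms. Let~$\fa$ be the set of real $A\in\aA$ such that~$e^{tA}$ is attainable for all $t\in\R$. By the Lie--Trotter formula, $\fa$ is a closed real subspace.

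\begin{lemma} \label{l4.1}
Suppose that each of the operators~$A$ and~$A'$ either belongs to~$\fa$ or equals~$L_U$ for some plane wave~$U$. If $M=[A,A']$ belongs to~$\aA$, then $M\in\fa$.
\end{lemma}

\begin{proof}
The operator $\Gamma_t=e^{tA}e^{tA'}e^{-tA}e^{-tA'}$ is attainable, and
$$
\Gamma_t-I=\int_0^t\!\!\int_0^te^{aA}e^{bA'}Me^{(t-b)A'}e^{(t-a)A}\,da\,db\ e^{-tA}e^{-tA'}.
$$
For $0\le t\le1$, it follows that $\|\Gamma_tv\|_s\le(1+Ct^2)\|v\|_s$. Since $\|e^{tA}v-v\|_s\le C|t|\,\|v\|_{s+1}$ for $|t|\le1$, and likewise for~$A'$, we also have $\|\Gamma_tv-e^{t^2M}v\|_s\le Ct^3\|v\|_{s+1}$. With $t=n^{-1/2}$, a telescoping sum gives $\|\Gamma_t^nv-e^Mv\|_s\le Cn^{-1/2}\|v\|_{s+1}$. Thus~$e^M$ is attainable. It remains to replace~$A$ by its real multiples.
\end{proof}

In particular, $\fg=\fa+i\fa$ is a closed complex Lie subalgebra of~$\aA$, and its real elements belong to~$\fa$.

\medskip
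{\sl Step~2: Symbols}.
Consider operators $e^{ik\cdot x}M(D)$ whose matrix symbol satisfies $\langle\xi\rangle^{-2N}M\in\FF L^1$ for some integer~$N$. They include the~$L_k$ and are closed under composition. Such an operator belongs to~$\aA$ if it preserves the divergence-free condition and $M\in\FF L^1$.

Its action on~$X$ is determined by its action on the fields~$w_\xi$ for almost all~$\xi$. Indeed, let $M\in\FF L^1$ and $M(\xi)\xi^\bot\equiv0$. Then $M=|\xi|^{-2}(M\xi)\otimes\xi$ away from the origin. For $u\in X$, the spectrum of~$M(D)u$ is therefore contained in~$\{0\}$, so this function is constant. By continuity $M(0)=0$, and averaging over large discs shows that the constant is zero.

We may thus extend the notation~$\Op_k(m)$ to any such operator that takes~$w_\xi$ to $m(\xi)w_{\xi+k}$. We have $L_k=\Op_k(\lambda_k)$, $\Op_0(m)=m(D)$ for $m\in\FF L^1$, and
\begin{equation} \label{4.3}
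\Op_{k'}(m')\Op_k(m)=\Op_{k+k'}\bigl(m'(\cdot+k)\,m\bigr).
\end{equation}

We identify functions on $\{\xi_1\ne0\}$ that are even in~$\xi_1$ with functions of the variable $z=\xi_2+i|\xi_1|$ in the upper half-plane~$\IH$. Put $\rho_j=|z+j|^{-2}$. For non-zero integers~$p$ and~$q$, relations~\eqref{4.2} and~\eqref{4.3} give $[L_{qe_2},L_{pe_2}]=pq\Op_{(p+q)e_2}(m_{p,q})$, where
\begin{equation} \label{4.4}
m_{p,q}=\xi_1^2\bigl((1-p^2\rho_0)(1-q^2\rho_p)-(1-q^2\rho_0)(1-p^2\rho_q)\bigr).
\end{equation}
The differences $\rho_j-\rho_0$ are symbols of order~$-3$ at infinity, so~$m_{p,q}$ is of order~$-1$. For large~$|\xi|$, the matrix symbol of this commutator can therefore be replaced by the symbol of order~$-1$
$$
pq\,m_{p,q}\,|\xi+k|^{-2}(\xi+k)^\bot\otimes\xi^\bot,\qquad k=(p+q)e_2.
$$
The resulting symbol is in~$\FF L^1$. By Lemma~\ref{l4.1} and bilinearity,
\begin{equation} \label{4.5}
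\Op_{(p+q)e_2}(m_{p,q})\in\fg.
\end{equation}
For $p=-q=j$, we find $m_{j,-j}=4j^3d_j$, where
\begin{equation} \label{4.6}
d_j(z)=\re\frac{\xi_1^2}{\bar z(z^2-j^2)}=\frac{\xi_1^2}{4|z|^2}\Bigl(\frac1{z-j}+\frac1{z+j}+\frac1{\bar z-j}+\frac1{\bar z+j}\Bigr).
\end{equation}
Let $\varrho=|\xi_1|\langle\xi\rangle^{-2}$. Each of the numbers $|z|$, $|z\pm j|$ is at least~$|\xi_1|$, and at most one of them is less than~$\frac12$. Hence $|d_j|\le C_j\varrho$.

\medskip
{\sl Step~3: Fourier multipliers}.

\begin{lemma} \label{l4.2}
Let $f\in C_0^\infty(\{\xi_1\ne0\})$ be even in~$\xi_1$. Then $f(D)\in\fg$. The same holds with the roles of~$\xi_1$ and~$\xi_2$ exchanged.
\end{lemma}

\begin{proof}
The two statements have the same proof. Fix an integer $n\ge1$ and set
$$
z^*=-\bar z-n,\qquad\IH_n=\{z\in\IH:\re z>-n/2\},\qquad m_p=m_{p,n-p},
$$
$$
\gamma_j(z)=d_j(z+n)-d_j(z),\qquad\gamma=(\gamma_1,\dots,\gamma_J).
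$$
Note that $\gamma(z^*)=\gamma(z)$ and $|\gamma|\le C\varrho$.

By~\eqref{4.3}, the bracket with~$\Op_0(d_j)$ multiplies the symbol of $\Op_{ne_2}(m)$ by~$\gamma_j$. Hence $\Op_{ne_2}(P(\gamma)m_p)\in\fg$ for any polynomial~$P$ and any $p\ne0,n$. We take the bracket of this operator with $\Op_{-ne_2}(m_{-p',p'-n})$, where $p'\ne0,n$, and note that $m_{-p',p'-n}(z+n)=m_{p'}(z^*)$. This gives
\begin{equation} \label{4.7}
\Op_0\bigl(\mu(z)-\mu(z-n)\bigr)\in\fg,\qquad\mu(z)=P(\gamma(z))\,m_p(z)\,m_{p'}(z^*).
\end{equation}

Inclusion~\eqref{4.7} remains true for any smooth function~$P$ that vanishes near the origin. Indeed, the functions $\gamma$, $m_p(z)$, $m_{p'}(z^*)$ and their $\xi$-derivatives up to order~$2$ are bounded by a fixed power of~$1/\varrho$. Let $P(y)=|y|^{2N}P_1(y)$ with~$N$ large. Then~$\mu$ extends to a $C^2$ function on~$\R^2$, and $\|\mu\|_{H^2}\le C\|P_1\|_{C^2}$, where the last norm is taken on a ball containing the range of~$\gamma$. It remains to approximate~$P_1$ by polynomials in that norm.

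We now establish two facts about an arbitrary point $z_0\in\IH_n$.

\smallskip
(i) {\it There is~$J$ such that, for any smooth~$f$ supported sufficiently close to~$z_0$, we have $f(z)+f(z^*)=P(\gamma(z))$ on~$\IH$ with a smooth~$P$ vanishing near the origin.}

Let $\Omega=\{z\in\IH:\re z\ge-n/2\}$. For $z\in\Omega$, formula~\eqref{4.6} shows that~$\gamma_j(z)$ is a rational function of~$j$. Its poles in the upper half-plane are among $z+n$, $-\bar z-n$, $z$, and~$-\bar z$. The point $z+n$ is always a pole: if it coincides with~$-\bar z$, the two residues have the same sign. It is the pole with the largest real part. A rational function is determined by its values at the positive integers, so the sequence $(\gamma_j(z))_{j\ge1}$ is non-zero and determines~$z$. Thus the functions~$\gamma_j$, which vanish at infinity in~$\Omega$, separate the points of the one-point compactification of~$\Omega$.

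Furthermore, the derivative of~$\gamma_j$ at~$z_0$ in any non-zero direction has a double pole at $j=z_0+n$, so it cannot vanish for all $j\ge1$. For large~$J$, the map~$\gamma$ is therefore an embedding of a small closed disc centred at~$z_0$. By compactness, we can increase~$J$ so that~$\gamma(z_0)$ is non-zero and lies outside the closure of the image of the rest of~$\Omega$. Then $f=P(\gamma)$ on~$\Omega$ for a smooth~$P$ supported near~$\gamma(z_0)$, and~(i) follows by symmetry.

\smallskip
(ii) {\it The vectors $(m_p(z_0),m_p(z_0^*))$, $p\in\Z\setminus\{0,n\}$, span~$\R^2$.}

Write~$z$ for~$z_0$ and $q=n-p$. Suppose that $c_1m_p(z)+c_2m_p(z^*)=0$ for all these~$p$, with real~$c_1$ and~$c_2$. This is then an identity between rational functions of~$p$. At $p=-z$, the function $\rho_p=((z+p)(\bar z+p))^{-1}$ has a simple pole, while~$\rho_q$ is regular because $\re z\ne-n/2$. Since $\rho_j(z^*)=\rho_{n-j}(z)$, it follows from~\eqref{4.4} that
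$$
c_1q^2(1-p^2\rho_0)=c_2p^2(1-q^2\rho_n)\quad\mbox{for $p=-z$, $q=z+n$}.
$$
This reduces to $c_1|z+n|^2(z+n)=c_2|z|^2z$. The numbers~$z$ and $z+n$ are linearly independent over~$\R$, so $c_1=c_2=0$.

\smallskip
Let~$f$ be supported sufficiently close to~$z_0$. By~(ii), there are indices $p_1,p_2,p'$ and smooth functions~$f_1,f_2$ with supports in that of~$f$ such that, on~$\IH_n$,
$$
\sum_if_i(z)\,m_{p_i}(z)\,m_{p'}(z^*)=f(z),\qquad\sum_if_i(z)\,m_{p_i}(z^*)=0.
$$
By~(i), $f_i(z)+f_i(z^*)=P_i(\gamma(z))$. The sum of the two corresponding functions~$\mu$ in~\eqref{4.7} equals~$f$ on~$\IH_n$ and vanishes on the rest of~$\IH$. A partition of unity now shows that $\Op_0(f(z)-f(z-n))\in\fg$ for every $f\in C_0^\infty(\IH_n)$.

A given $f\in C_0^\infty(\IH)$ is supported in~$\IH_n$ for all large~$n$, and we average over $N<n\le2N$. If~$\check f$ is the kernel of~$f(D)$, then the average of the shifted multipliers has kernel $\check f(x)\,N^{-1}\sum_ne^{inx_2}$. This tends to zero in~$L^1$ by dominated convergence. Hence $f(D)\in\fg$.
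\end{proof}

Any real radial function in $C_0^\infty(\R^2\setminus\{0\})$ is the sum of two functions of the types in Lemma~\ref{l4.2}. Its exponential is therefore the symbol of an attainable multiplier. We deduce that
\begin{equation} \label{4.8}
m(D)\mbox{ is attainable for any radial $m\in C_0^\infty(\R^2)$ with $m\ge0$, $m(0)=1$}.
\end{equation}
Indeed, if $m=1$ near the origin, we use the symbols $m_N=\bigl(m+(1-m)/N\bigr)^{\chi_N}$, for which $\langle\xi\rangle^{-4}(m_N-m)\to0$ in~$H^2$. In the general case, we use the symbols $m+\chi_{1/N}(1-m)$, which converge to~$m$ in~$\FF L^1$.

\medskip
{\sl Step~4: Frequency shifts}.

\begin{lemma} \label{l4.3}
If $k\ne0$ and $m\in C_0^\infty(\R^2\setminus\{0,-k\})$, then $\Op_k(m)\in\fg$.
\end{lemma}

\begin{proof}
For non-zero points~$\xi$ and $\zeta=\xi+k$, we write $\xi\to\zeta$ if $\Op_k(m)\in\fg$ for all~$m$ supported sufficiently close to~$\xi$. By a partition of unity, it suffices to show that this holds whenever $k\ne0$.

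Assume first that $\xi_1\zeta_1k_1k_2\lambda_k(\xi)\ne0$. Let~$f_1$ be the extension of~$m/\lambda_k$ that is even in the first variable. Let~$f_2$ be even in the first variable, equal to~$1$ near~$\zeta$, and supported close to the points $(\pm\zeta_1,\zeta_2)$. By Lemmas~\ref{l4.1} and~\ref{l4.2}, $[f_2(D),[f_1(D),L_k]]\in\fg$. Since $f_1f_2=0$, the symbol of this operator is
$$
-\bigl(f_2(\cdot+k)f_1+f_1(\cdot+k)f_2\bigr)\lambda_k.
$$
The second product vanishes because $k_2\ne0$. The first vanishes near $(-\xi_1,\xi_2)$ because $k_1-\xi_1\ne\pm\zeta_1$. The symbol thus equals~$-m$, and $\xi\to\zeta$. The same holds with~$\xi_2\zeta_2$ in place of~$\xi_1\zeta_1$.

Consequently, for any $\xi\ne0$, both $\xi\to\zeta$ and $\zeta\to\xi$ hold for all $\zeta\in\xi+\Z^2$ outside finitely many lines and a circle. Given distinct non-zero points~$\xi$ and $\xi'\in\xi+\Z^2$, we can therefore find~$\zeta$ with $\xi\to\zeta\to\xi'$. We take the bracket of the two corresponding operators. By~\eqref{4.3}, one of the two products vanishes, since $\xi'\ne\xi$, and the other gives $\xi\to\xi'$.
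\end{proof}

We can now prove Proposition~\ref{p2.6}. In the rest of this proof, we identify multipliers with their symbols. Given $A\in\KK$, choose a radial function $\psi\ge0$ in $C_0^\infty(\{|\xi|>\frac12\})$ that equals~$1$ on all input and output frequencies of~$A$. For a large integer~$N$, set
$$
J=\sum_\pm\Op_{\pm Ne_1}(\psi),\qquad J'=\tfrac12\sum_\pm\Op_{\mp Ne_1}\bigl(\psi(\cdot\mp Ne_1)\bigr).
$$
Then $J'J=\psi^2$ and $J^2=(AJ')^2=0$. By Lemma~\ref{l4.3}, the operators $I+J=e^J$ and $I+AJ'=e^{AJ'}$ are attainable. Let $\psi'\ge0$ be a radial function in $C_0^\infty(\{N/2<|\xi|<2N\})$ equal to~$1$ on the output frequencies of~$J$. Let~$\theta'$ be a filter equal to~$1$ on the support of~$\theta$. Then
$$
(\theta+\psi)(I+AJ')(\theta'+\psi')(I+J)(\theta'+\psi)=\theta+A,
$$
and the three multipliers on the left are attainable by~\eqref{4.8}.

\subsection{Multiplication: proof of Theorem~\ref{t2.3}}
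\label{s4.3}
Consider maps $F:X\to X$ whose values have spectra in a fixed compact subset of $\{|\xi|>\frac12\}$. We call~$F$ {\it realisable\/} if $\theta(D)+F$ is attainable for every filter~$\theta$. By Proposition~\ref{p2.6}, operators of class~$\KK$ are realisable. If~$F$ is realisable and $A\in\KK$, then~$AF$ is realisable, because $(\theta(D)+A)\circ(\theta'(D)+F)=\theta(D)+AF$ for~$\theta'$ as above.

Let $f_1(u),\dots,f_l(u)$ be real functions of~$x$ with spectra in a fixed disc, and set
$$
F(u)=\sum_{i=1}^l\nabla^\bot\bigl(f_i(u)\cos(k_i\cdot x)\bigr),\qquad k_i\in\Z^2.
$$
We call the family~$\{f_i\}$ {\it computable\/} if~$F$ is realisable whenever the points $0$, $\pm k_1,\dots,\pm k_l$ are sufficiently far apart. The function~$f_i$ is recovered from~$F$ by multiplying the stream function by $2\cos(k_i\cdot x)$ and discarding high frequencies. Hence operators of class~$\KK$ can change the vectors~$k_i$, and it suffices to check the definition for one such choice. For the same reason, a family remains computable if we adjoin linear combinations or translates of its members. By Proposition~\ref{p2.5}, we can also adjoin the constant~$1$.

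\begin{lemma} \label{l4.4}
A computable family remains computable if we adjoin the square of one of its members.
\end{lemma}

\begin{proof}
Let~$f$ be that member. Take $k=(K,K)$ with a large integer~$K$, and put
$$
V_N=N^{-1}\nabla^\bot\bigl(f\cos(k\cdot x)\sin Nx_2+f\sin(k\cdot x)\sin Nx_1\bigr).
$$
For large~$N$ and any $\tau>0$, the map $F+\tau^{-1/2}V_N$ has the form~$A'F$ with $A'\in\KK$, so it is realisable. Let $A\in\KK$ be a multiplier, independent of~$N$, whose symbol equals~$1$ on the spectrum of~$F$ and equals $2|\xi|^2/(\xi_1\xi_2)$ on that of $\sigma=f^2\cos(2k\cdot x)$. For large~$N$, we have $(\theta(D)+A)V_N=0$. By~\eqref{4.1}, as $\tau\to0$,
$$
(\theta(D)+A)\,S_\tau\bigl(\theta'(D)u+F+\tau^{-1/2}V_N\bigr)\to\theta(D)u+F-(\theta(D)+A)\BB(V_N).
$$
The right-hand side is thus an attainable map. Up to~$O(N^{-1})$ and terms with frequencies of order~$N$, the tensor $V_N\otimes V_N$ equals
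$$
\tfrac14f^2I+\tfrac14\sigma\,(e_1\otimes e_1-e_2\otimes e_2).
$$
The first summand is annihilated by~$\Pi\diver$. The image of the second has vorticity $-\frac12\p_1\p_2\sigma$ and is annihilated by~$\theta(D)$. Therefore $-(\theta(D)+A)\BB(V_N)\to\nabla^\bot\sigma$ as $N\to\infty$, and $F+\nabla^\bot\sigma$ is realisable.
\end{proof}

The function $f(x)=\int u(y)\cdot\phi(y-x)\,dy$ is computable by Proposition~\ref{p2.6}, and $f(2\pi n)=\ell_n(u)$. Let~$G$ be a polynomial. By Lemma~\ref{l4.4} and polarisation, the function $f_G=G(f(\cdot+2\pi m),\,m\in\NN)$ is computable. Poisson's formula gives
$$
\sum_{n\in\Z^2}f_G(2\pi n)\,\phi_n=(2\pi)^{-2}\sum_{k\in\Z^2}\phi*(e^{ik\cdot x}f_G),
$$
and only finitely many terms on the right are non-zero. This field is obtained from the stored function~$f_G$ by an operator of class~$\KK$, so it defines a realisable map.

This proves Theorem~\ref{t2.3} for polynomial~$G$ and for~$u_0$ in a bounded subset of~$X$. For~$u_0$ in a ball of~$L^\infty$, we first apply~$S_{\tau'}$ with a small~$\tau'$. This takes the ball to a bounded subset of~$X$ and, by the equation, changes~$\ell_n(u)$ and~$\theta(D)u$ by~$O(\tau')$, uniformly. The case of a continuous~$G$ follows from the Weierstrass theorem, since $c_\phi<\infty$.

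\subsection{Construction of the force: proof of Proposition~\ref{p2.7}}
\label{s4.4}
Let $\pi_1(y)=\max(-1,\min(1,y))$ and $R_*=c_\phi+2$. We fix a filter~$\theta$ with a non-negative kernel; a normalised convolution square of a non-negative radial bump will do. For $L\ge1$, the operator $H_L=\theta(LD)$ is a contraction in~$L^\infty$, and we have $H_L\phi_n=0$ and $\ell_n(H_Lu)=0$.

We first construct a periodic control that stores the signs of the coordinates indefinitely, while friction removes the low frequencies.

\begin{lemma} \label{l4.5}
For any $R>0$, there are $\tau>0$ and a $\tau$-periodic function $\eta_R\in C^\infty(\R,E)$, vanishing near $t=0$, with the following property. If $\|u_0\|_\infty\le R$, then the solution with $f=\eta_R$ satisfies, for all $j\ge1$ and $n\in\Z^2$,
$$
\|u(j\tau)\|_\infty\le Re^{-\alpha j\tau/2}+R_*-1,\qquad\pm\ell_n(u(j\tau))\ge\tfrac34\ \mbox{ if }\ \pm\ell_n(u_0)\ge\tfrac12.
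$$
\end{lemma}

\begin{proof}
Put $A=R+R_*$. Choose~$\tau$ so small that, on~$[0,\tau]$, unforced solutions with $\|u_0\|_\infty\le A$ are bounded by~$2A$ and each of their coordinates varies by at most~$\frac14$. Since $\|H_L\BB(u)\|_\infty\le CL^{-1}\|u\|_\infty^2$, these solutions satisfy
$$
\|H_Lu(t)\|_\infty\le e^{-\alpha t}\|H_Lu_0\|_\infty+C_A/L.
$$
We apply Theorem~\ref{t2.3} with radius~$2A$, accuracy $\delta<\tau/2$, the filter~$\theta(L\xi)$, $\NN=\{0\}$, and $G(y)=\pi_1(4y)$. We place the resulting control at the end of~$[0,\tau]$, precede it by zero, and extend periodically.

Define $q_0=R$ and $q_{j+1}=e^{-\alpha\tau/2}q_j+C_A/L+\delta$. For large~$L$ and small~$\delta$, we have $q_j\le Re^{-\alpha j\tau/2}+1$. By induction,
$$
\|H_Lu(j\tau)\|_\infty\le q_j,\qquad\|u(j\tau)\|_\infty\le q_j+c_\phi\le A.
$$
If $\pm\ell_n\ge\frac12$ at the start of a period, then $\pm\ell_n\ge\frac14$ when the control is switched on. Hence $\pm\ell_n\ge1-\delta\|\phi\|_{L^1}\ge\frac34$ at the end of that period.
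\end{proof}

We now define~$h$; the order of the choices matters. First fix $\eta_*=\eta_{R_*}$. Then choose $\Lambda\ge\Lambda_0$ so large that $|\eta_*|+|\curl\eta_*|$ and $|u^\pm|+|\curl u^\pm|$ do not exceed~$\Lambda^{0.01}$. One period of~$h$ consists of three parts.

\begin{enumerate}
\item The control of Theorem~\ref{t2.3} with radius~$\Lambda$, the filter~$\theta$, $\NN=\{0,e_1,e_2\}$, and $G=\pi_1(2\,{\rm median})$. The accuracy is chosen so that $\delta\le1$ and $\delta\|\phi\|_{L^1}\le\frac14$. This takes the ball of radius~$\Lambda$ in~$L^\infty$ into the ball of radius $\Lambda+R_*$.
\item The control~$\eta_{\Lambda+R_*}$, applied for a whole number of its periods, until the latter ball is taken into the ball of radius~$R_*$. Let~$T_1$ be the end of this part.
\item The control~$\eta_*$, applied for a whole number of its periods, up to a time~$T$ so large that $|h|+|\curl h|\le(T-T_1)^{0.01}$ on~$[0,T_1]$.
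\end{enumerate}

The $T$-periodic extension of~$h$ is smooth and has two properties. The first is that, for any $u_0\in L^\infty$ and $n\in\Z^2$,
\begin{equation} \label{4.9}
\|u_0\|_\infty\le\Lambda\ \mbox{ and }\ \pm\mathop{\rm median}_{m\in\NN}\ell_{n+m}(u_0)\ge\tfrac12\quad\Longrightarrow\quad\pm\ell_n(S_T^hu_0)\ge\tfrac34.
\end{equation}
The second is that, for any integer~$k$,
\begin{equation} \label{4.10}
|h|+|\curl h|\le\bigl(\Lambda^2+|t-kT|^2\bigr)^{0.005}\quad\mbox{for $t\le kT$}.
\end{equation}
Thus the long third part allows us to apply Proposition~\ref{p3.1} at the times~$kT$ with the parameter~$\Lambda$, although the first two parts were chosen after~$\Lambda$ and may be very large.

Suppose that the conclusion of Proposition~\ref{p2.7} fails for every $\delta=1/i$, with solutions~$u_i$, paths~$\Psi_i$, and sites~$(k_i,n_i)$. We may assume that the sign is~$+$ and, by spatial periodicity of~$h$ and~$u^+$, that $n_i=0$. We apply Proposition~\ref{p3.1} with centres~$(t_0,x_0)$, where $k_iT\le t_0\le k_iT+T$. In view of~\eqref{2.3}, its hypotheses hold in each of the following cases:
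\begin{itemize}
\item with the parameter $C\langle x_0\rangle^{1/10}$, for all~$i$;
\item with a constant parameter depending only on~$h$ and~$\Lambda$, for $i\ge i(x_0)$;
\item with the parameter~$\Lambda$, for $t_0=t_1=k_iT$ and $i\ge i(x_0)$, by~\eqref{4.10}.
\end{itemize}
By the first case and Lemma~\ref{l3.2}, a subsequence of $u_i(k_iT+\cdot)$ converges on~$[0,T]$ to a solution~$u$ with $\Psi=0$. The coordinates~$\ell_n$ converge too, by dominated convergence. By the second case, $u$ is bounded, so $u(T)=S_T^hu(0)$. By the third, $\|u(0)\|_\infty\le\Lambda$. In the limit, the median of the numbers~$\ell_m(u(0))$, $m\in\NN$, is at least~$\frac12$, while $\ell_0(u(T))\le\frac12$. This contradicts~\eqref{4.9} and proves Proposition~\ref{p2.7}.

\subsection{Peierls argument: proof of Theorem~\ref{t2.2}}
\label{s4.5}
We use the maximum norm on~$\Z^3$, and two sites are adjacent if they are at distance~$1$. The {\it predecessors\/} of~$(k,n)$ are the sites $(k-1,n+m)$ with $m\in\{0,e_1,e_2\}$. The next lemma is the combinatorial core of Toom's theorem~\cite{To}. We recall its proof, following~\cite{Ga}.

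\begin{lemma} \label{l4.6}
Let $\EE\subset\WW\subset\{(k,n):k\ge1\}$. Suppose that every site of $\WW\setminus\EE$ has at least two predecessors in~$\WW$. Then every site of~$\WW$ belongs to a finite connected set~$\TT$ such that $|\TT|\le4\,|\TT\cap\EE|$.
\end{lemma}

\begin{proof}
The functions $a_1=-3n_1-k$, $a_2=-3n_2-k$, and $a_3=3n_1+3n_2+2k$ have zero sum. For each~$i$, every site of $\WW\setminus\EE$ has a predecessor in~$\WW$ at which~$a_i$ is larger by~$1$. Join the sites of $\WW\setminus\EE$ to their predecessors in~$\WW$. A {\it $k$-cluster\/} is a connected component of the restriction of this graph to times $\le k$.

We prove by induction on~$k$ that any sites $v_1,v_2,v_3$ of time~$k$ in one $k$-cluster lie in a connected subset~$\TT$ of that cluster such that
$$
|\TT|+\sum_ia_i(v_i)\le4\,|\TT\cap\EE|-3.
$$
The lemma is the case $v_1=v_2=v_3$. The claim is clear if the cluster is a single site of~$\EE$; this includes the case $k=1$. Otherwise, the~$v_i$ are not in~$\EE$, and we choose predecessors $w_i\in\WW$ with $a_i(w_i)=a_i(v_i)+1$.

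The $(k-1)$-clusters contained in our cluster are linked by {\it forks}, that is, by pairs of predecessors of one site. Take a minimal tree, made of $l+1$ clusters and~$l$ forks, that contains the clusters of $w_1,w_2,w_3$. For a cluster or fork~$Y$ of the tree, let~$w_i^Y$ be the site through which one leaves~$Y$ on the way to~$w_i$. If~$Y$ is the cluster of~$w_i$, let $w_i^Y=w_i$. Each junction of a fork with a cluster is used exactly once for each~$i$, and $\sum_ia_i=0$. Hence
$$
\sum_Y\sum_ia_i(w_i^Y)=\sum_ia_i(w_i)=\sum_ia_i(v_i)+3.
$$
A fork contributes at most~$3$ to the left-hand side. We apply the induction hypothesis to the sites~$w_i^Y$ in each of the $l+1$ clusters, and let~$\TT$ consist of the resulting disjoint sets and the~$v_i$. By minimality, every junction is one of the sites~$w_i^Y$ of its cluster, so~$\TT$ is connected. Finally,
$$
|\TT|\le3+4\,|\TT\cap\EE|-3(l+1)-\Bigl(\sum_ia_i(v_i)+3-3l\Bigr),
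$$
which is the required inequality.
\end{proof}

Let~$h$ be given by Proposition~\ref{p2.7}. We treat the sign~$+$, the other case being identical. Consider the solution~$u^N$ of Theorem~\ref{t3.5}(c) with $u_0=u^+$. Let~$\WW$ be the set of sites~$(k,n)$, $k\ge0$, at which $\ell_n(u^N(kT))<\frac12$; it contains no site with $k=0$. Let~$\EE$ be the set of sites of~$\WW$ with fewer than two predecessors in~$\WW$.

We have $[\chi_N\Psi]\le C[\Psi]$. By Proposition~\ref{p2.7}, for any $p\in\EE$ there is therefore a site $q\in\Z^3$ such that $\Theta_q>c\,\e^{-1}(1+|p-q|)^{1/1000}$. For $j\ge0$, we call~$q$ a {\it $j$-defect\/} if $\Theta_q>c\,\e^{-1}2^{j/1000}$. Then every site of~$\EE$ is at distance less than~$2^{j+1}$ from a $j$-defect, for some~$j$. By Lemma~\ref{l3.4}, for small~$\e$, any~$l$ given sites are all $j$-defects with probability at most~$\beta_j^l$, where
$$
\beta_j=\exp\bigl(-c\,\e^{-2}2^{j/500}\bigr).
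$$

Fix a site~$p_0$. For each~$j$, we partition~$\Z^3$ into cubes of side $b_j=2000\cdot2^{4j}$. A {\it chain of length~$l$} is a sequence of~$l$ cubes that starts from the cube of~$p_0$ and in which consecutive cubes are equal or adjacent. There are at most~$27^l$ such chains. The {\it neighbourhood\/} of a chain is the union of the concentric cubes of side~$5b_j$. Let~$\Omega_0$ be the event that, for some $j\ge0$ and $l\ge1$, the neighbourhood of a chain of length~$l$ contains at least~$l$ sites that are $j$-defects. For small~$\e$,
\begin{equation} \label{4.11}
\IP(\Omega_0)\le\sum_{j,l}27^l\binom{125\,b_j^3\,l}{l}\beta_j^l\le\sum_{j,l}\bigl(Cb_j^3\beta_j\bigr)^l\le e^{-c/\e^2}.
\end{equation}

Suppose that~$\Omega_0$ does not occur, and let~$\TT$ be a finite connected set containing~$p_0$. It can be traversed by a path of fewer than~$2|\TT|$ steps starting from~$p_0$. Recording the current cube after every~$b_j$ steps, we obtain a chain of length $l\le2|\TT|/b_j+1$. Its neighbourhood contains all sites within distance~$2^{j+1}$ of~$\TT$. Hence at most $l-1\le2|\TT|/b_j$ of these sites are $j$-defects. Each $j$-defect accounts for at most~$2^{3(j+2)}$ sites of~$\EE$, so that
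$$
|\TT\cap\EE|\le\sum_{j\ge0}\frac{2|\TT|}{b_j}\,2^{3(j+2)}=\frac{256}{2000}\,|\TT|<\frac14\,|\TT|.
$$
By Lemma~\ref{l4.6}, $p_0\notin\WW$. The event~$\Omega_0$ does not depend on~$N$. Letting $N\to\infty$ and using~\eqref{3.5} and~\eqref{4.11}, we obtain~\eqref{2.2}.

\smallskip
It remains to construct the stationary measures. Let~$\mu_l^\pm$ be the average over $0\le k<l$ of the laws of~$u(kT)$ with $u_0=u^\pm$. By uniqueness of solutions, these laws are invariant under the translations by~$2\pi\Z^2$. By Theorem~\ref{t3.5}(a), we have $\inf_l\mu_l^\pm(\XX_K)\to1$ as $K\to\infty$. A subsequence therefore converges weakly to a measure~$\mu^\pm$ on~$\XX$ with the same invariance.

Let~$\varphi$ be a bounded function that is continuous on every~$\XX_K$. By the Tietze extension theorem, its integrals also converge along this subsequence. In view of Theorem~\ref{t3.5}(b), this applies to the image of any bounded continuous function under the Markov operator. The Krylov--Bogolyubov argument now shows that~$\mu^\pm$ is stationary. Since~$\ell_0$ is continuous on every~$\XX_K$, inequality~\eqref{2.2} passes to the limit:
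$$
\mu^\pm\bigl\{\pm\ell_0\ge\tfrac12\bigr\}\ge1-e^{-c/\e^2}.
$$
For small~$\e$, the right-hand side exceeds~$\frac12$, and so $\mu^+\ne\mu^-$. Theorem~\ref{t2.2} is proved.

\end{document}
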